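\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\irr}{\mathrm{Irr}}
\newcommand{\ibr}{\mathrm{IBr}}
\newcommand{\ind}{\mathrm{Ind}}
\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\out}{\mathrm{Out}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\tr}{\mathrm{Tr}}

\title{Fields of character values and composition factors of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thompson has shown that a cyclic composition factor of a finite group with rational character table has order at most $11$, and conjectured that the order is at most $5$. We prove this conjecture, which completes the list of composition factors of rational groups. We also show that in any finite group, the orders of the non-alternating composition factors are bounded in terms of the exponent of the Galois group of the field of character values.
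\end{abstract}

\section{Introduction}

A basic reason to study the fields of values of the characters of a finite group $G$ is that they constrain the structure of $G$. These fields have been computed for many groups which are close to simple, for example by Turull \cite{Tur} for $SL_n(q)$ and by Schaeffer Fry and Vinroot \cite{SFV} for $SU_n(q)$. In this paper we go in the other direction, and ask which composition factors an arbitrary finite group can have when its fields of values are small.

The classical case is that of a \emph{rational} group, all of whose characters are rational-valued. Gow \cite{Gow} proved in 1976 that the order of a solvable rational group has no prime divisor larger than $5$. Feit and Seitz \cite{FS} found the nonabelian composition factors of rational groups, which are the alternating groups and five groups of Lie type. Thompson \cite{Tho} proved that the cyclic composition factors have order at most $11$, and conjectured that Gow's bound holds without solvability. We prove Thompson's conjecture by excluding the primes $7$ and $11$.

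Less is known for larger fields. Let $\Q(G)$ be the field generated by the character table of $G$. For solvable $G$, Farias e Soares \cite{FeS} bounded the prime divisors of $|G|$ in terms of $[\Q(G):\Q]$, and Chillag and Dolfi \cite{CD} and Tent \cite{Ten} obtained bounds from the fields of individual classes or characters. Trefethen \cite{Tre} extended the theorem of Feit and Seitz on nonabelian factors to groups whose characters have fields of bounded degree. To our knowledge, the cyclic composition factors of nonsolvable groups have been bounded only in the rational case. We bound all non-alternating composition factors, the cyclic ones being the main point, in terms of the exponent of $\gal(\Q(G)/\Q)$ alone. This exponent is bounded under each of the hypotheses just mentioned. We do not make the bound explicit, and both of our theorems depend on the classification of finite simple groups.

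As in \cite{FeS, Heg, Tho}, our starting point is that every vector in an abelian chief factor must be an eigenvector, with a prescribed eigenvalue, of some group element. The use of invariant forms and of eigenvector counts also goes back to this earlier work. These ideas cannot by themselves exclude $7$ and $11$, as the subgroups $SL_2(3)<Sp_2(7)$ and $SL_2(5)<Sp_2(11)$ show. The difficulty is that rationality is lost on passing to the stabilizer of a block of imprimitivity. We retain enough of it by following only those characters which lie over a suitable character of a normal subgroup.

The paper is arranged in the following way. Section \ref{sec:Chars} contains general facts on modules and Brauer characters, together with the results we quote. In Section \ref{sec:Initial} we restrict symplectic modules in characteristics $7$ and $11$ to normal subgroups, and in Section \ref{sec:Normal} we examine the normal subgroups which can occur. Section \ref{sec:Semisimple} supplies certain irrational elements in groups of Lie type. Our main results, Theorems \ref{thm:rational} and \ref{thm:exponent}, are stated and proved in Section \ref{sec:Main}.

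\subsection*{Notation}

We write $\irr(X)$ for the set of irreducible complex characters of a finite group $X$, and $\ibr(X)$ for its set of irreducible Brauer characters at the prime $p$. Restriction to a subgroup $N$ is denoted by a subscript $N$. We use the Clifford theory of Brauer characters \cite[Chapter 8]{Nav} freely. The \emph{constituents} of an $\F_pX$-module are its composition factors over $\bar\F_p$, or their Brauer characters. A constituent is \emph{symplectic}, respectively \emph{orthogonal}, if it has a nonzero invariant alternating, respectively symmetric, bilinear form. It cannot be both when $p$ is odd.

A \emph{component} of $X$ is a subnormal quasisimple subgroup. The generalized Fitting subgroup $F^*(X)$ is the central product of the Fitting subgroup $F(X)$ and the components, and it contains its centralizer.

Let $\Gamma=\gal(\Q^{\mathrm{ab}}/\Q)$. If $\sigma\in\Gamma$ raises the roots of unity of order $|g|$ to the power $a$, we put $g^\sigma=g^a$. Thus $\sigma\chi(g)=\chi(g^\sigma)$ for ordinary and Brauer characters $\chi$. For a positive integer $m$, let
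\[\Delta=\Delta_m=\{\sigma^m \mid \sigma\in\Gamma\}.\]
The exponent of $\gal(\Q(G)/\Q)$ divides $m$ if and only if $\Delta_m$ fixes every character of $G$, that is, if and only if $g$ is conjugate to $g^\sigma$ for all $g\in G$ and $\sigma\in\Delta_m$. This condition passes to quotients.

\section{Modules and Characters}\label{sec:Chars}

\subsection{The Eigenvector Property}

Let $\omega\in\F_p^\times$. A nonzero $\F_pX$-module $W$ has the \emph{$\omega$-eigenvector property} if for each $w\in W$ there is some $x\in X$ with $xw=\omega w$.

\begin{lemma}\label{lem:chief}
Suppose that $\Delta_m$ fixes every character of $G$. Let $V$ be a chief factor of $G$ of $p$-power order, and put $H=G/C_G(V)$. Then $V$ is a faithful irreducible $\F_pH$-module with the $\omega$-eigenvector property for every $m$th power $\omega\in\F_p^\times$, and $\Delta_m$ fixes every member of $\ibr(H)$.
\end{lemma}

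\begin{proof}
Use the conjugacy of $g$ and $g^\sigma$, first in a quotient of $G$ which has $V$ as a normal subgroup, and then in $H$.
\end{proof}

\begin{lemma}\label{lem:eigen}
Let $W$ be an $\F_pX$-module of dimension $n$ with the $\omega$-eigenvector property.
\begin{enumerate}
\item If $X$ permutes the nonzero summands of $W=W_1\oplus\cdots\oplus W_k$, then $W_1$ has the $\omega$-eigenvector property for its stabilizer.
\item If $\omega$ has prime order $\ell$, the elements $x$ in the definition may be taken to be $\ell$-elements.
\item More than $p^{n/2}$ subspaces of dimension at most $n/2$ are needed to cover $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element with an eigenvector in $W_1$ stabilizes $W_1$, which gives (1). For (2), replace $x$ by its $\ell$-part. For (3), note that $p^n-1=(p^{n/2}-1)(p^{n/2}+1)$.
\end{proof}

\subsection{Galois Action on Brauer Characters}

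Let $\delta(e)$ be the length of the $\Delta_m$-orbit of a root of unity of order $e$. If $e$ has $j$ distinct prime divisors, then $a^m\equiv1\pmod e$ has at most $2m^j$ solutions. Since $m^j=e^{o(1)}$ and $|(\Z/e\Z)^\times|=e^{1-o(1)}$, there is some $c=c(m)>0$ such that
\begin{equation}\label{eq:delta}
\delta(e)\geq c\sqrt e\qquad\text{for all } e\geq 1.
\end{equation}

A Galois conjugate of a Brauer character need not be a Brauer character. The next lemma deals with this in the one case where it concerns us.

\begin{lemma}\label{lem:altgalois}
Let $p$ be odd and $12\mid m$. Let $N$ be a central product of quasisimple groups whose simple quotients are alternating of degree at least $8$, and let $N\lhd Y=N\langle y\rangle$ with $y$ a $p$-regular element. Then $\Delta$ fixes each member of $\ibr(N)$ and permutes $\ibr(Y)$.
\end{lemma}

\begin{proof}
The group $S_s$ is rational, and at most four classes of $2.A_s$ or of $2.S_s$ lie above one of its classes. So $\Delta$ fixes all classes of these double covers, and the first statement follows.

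Each member of $\ibr(Y)$ is induced from an extension of some $\theta\in\ibr(N)$ to its stabilizer. We may therefore assume that $\theta$ is $Y$-invariant, and show that $\Delta$ permutes its extensions. Let $\hat N$ be the direct product of the groups $2.A_s$ which cover the factors of $N$. Let a cyclic group $\langle c\rangle$ of order $2|y|$ act on $\hat N$ as $y$ does, so that $Y$ is a quotient of $\hat Y=\hat N\rtimes\langle c\rangle$ by a $p'$-group. The extensions of $\theta$ to $\hat Y$ differ by linear characters of $\langle c\rangle$, so it is enough to find one which is fixed by $\Delta$.

Let $K=2.A_s$ be a factor of $\hat N$, let $\langle c^j\rangle$ be its stabilizer, and let $\theta_1\in\ibr(K)$ lie under $\theta$. Then $c^j$ acts on $K$ as an element $g$ of $2.S_s$, and $|g|$ divides $|c^j|$. Extend $\theta_1$ to $K\langle g\rangle$ and pull back to $K\rtimes\langle c^j\rangle$. This extension is fixed by $\Delta$. Apply tensor induction, and take the product over the $\langle c\rangle$-orbits of factors. We obtain an extension of $\theta$ whose values are products of values of $\Delta$-fixed characters.
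\end{proof}

\begin{lemma}\label{lem:descent}
Let $p$ be odd and $12\mid m$. Let $N\lhd H$ be either a $p'$-group or a group as in Lemma \ref{lem:altgalois}. Let $M\lhd N$ and $S=N_H(M)$, and suppose that $\psi\in\ibr(S)$ lies over a member of $\ibr(N)$ with kernel $M$. Then $\ind_S^H(\psi)$ is irreducible, and if it is fixed by $\Delta$, then so is $\psi$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the set of members of $\ibr(N)$ with kernel $M$. Their stabilizers lie in $S$, so $\chi=\ind_S^H(\psi)$ is irreducible by the Clifford correspondence. Let $y\in S$ be $p$-regular and put $Y=N\langle y\rangle$. By Mackey's formula, $\psi_Y$ is the sum, with multiplicities, of those constituents of $\chi_Y$ which lie over $\Theta$. Now $\Delta$ permutes $\ibr(Y)$ and preserves the subset lying over $\Theta$. This is clear if $N$ is a $p'$-group, and otherwise follows from Lemma \ref{lem:altgalois}. So if $\Delta$ fixes $\chi$, it fixes $\psi(y)$.
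\end{proof}

\subsection{Known Results}

Let $\cL$ consist of the alternating groups $A_s$ with $s\geq5$ and the five groups
\[PSp_4(3),\quad Sp_6(2),\quad \Omega_8^+(2),\quad PSL_3(4),\quad PSU_4(3).\]

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item {\rm (Feit and Seitz \cite{FS})} The nonabelian composition factors of rational groups are exactly the members of $\cL$.
\item {\rm (Thompson \cite{Tho})} A cyclic composition factor of a rational group has order at most $11$.
\end{enumerate}
\end{theorem}

In the following, (1) is from \cite{KT}, (2) follows from \cite{Jam}, and (3) can be read from \cite{Atlas, HM}.

\begin{proposition}\label{prop:degrees}
Consider irreducible representations over $\bar\F_p$, with $p$ odd.
\begin{enumerate}
\item For $s\geq8$, a faithful representation of $2.A_s$ has degree at least $2^{\lfloor (s-2-\kappa)/2\rfloor}$, where $\kappa=1$ if $p\mid s$ and $\kappa=0$ otherwise.
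\item For $s\geq15$, the only nontrivial representation of $A_s$ of degree less than $s(s-5)/4$ is the deleted permutation module, of dimension $s-1$ or $s-2$.
\item Let $p\in\{7,11\}$. The nontrivial representations of $T$ and of its double covers include no symplectic one of degree at most $b$, where $(T,b)$ is any of
\[(PSp_4(3),10),\ (Sp_6(2),14),\ (\Omega_8^+(2),20),\ (PSL_3(4),8),\ (PSU_4(3),14),\ (A_8,12),\ (A_9,12).\]
The faithful representations of $2.A_6$ and $2.A_7$ of degree at most $6$ have degree $4$. For $2.A_7$ there is just one when $p=7$, and they are not self-dual when $p=11$.
\end{enumerate}
\end{proposition}

We also need P.~Hall's theorem \cite[Theorem 5.4.9]{Gor}. If $r$ is a prime and all characteristic abelian subgroups of an $r$-group $R$ are cyclic, then $R$ is the central product of a group which is extraspecial or trivial and a group $D$. Here $D$ is cyclic, or $r=2$ and $D$ is dihedral, semidihedral or quaternion of order at least $16$. In particular, $\Phi(R)$ is cyclic. If $R$ is a nonabelian $2$-group whose characteristic abelian subgroups have order at most $2$, then $R$ is extraspecial.

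\section{Initial Results on Symplectic Modules}\label{sec:Initial}

In this section and the next, $p\in\{7,11\}$, and $\omega\in\F_p^\times$ has order $\ell=(p-1)/2\in\{3,5\}$. Let $W$ be an $\F_p$-space with a nondegenerate alternating form $(\ ,\ )$. We call $X\leq Sp(W)$ an \emph{$\omega$-group} if $W$ is an irreducible $\F_pX$-module with the $\omega$-eigenvector property.

Since $\omega^2\neq1$, the $\omega$-eigenspace of any element of $Sp(W)$ is totally isotropic. This has two consequences.

\begin{lemma}\label{lem:count}
Let $X\leq Sp(W)$ be an $\omega$-group, and let $n=\dim W$.
\begin{enumerate}
\item The group $X$ has more than $p^{n/2}$ nontrivial $\ell$-elements.
\item If $X$ permutes the nonzero summands of $W=W_1\oplus\cdots\oplus W_k$, then they are mutually orthogonal, and the stabilizer of $W_1$ induces an $\omega$-group on $W_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
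Part (1) follows from Lemma \ref{lem:eigen}. For (2), take nonzero $u\in W_i$ and $w\in W_j$ with $i\neq j$, and an $\ell$-element $x$ with $x(u+w)=\omega(u+w)$. Then $x$ preserves $\{W_i,W_j\}$, and it fixes both members since its order is odd. Hence $u$ and $w$ are $\omega$-eigenvectors of $x$, and $(u,w)=0$. So $W_1$ is nondegenerate. It is irreducible for its stabilizer because $W$ is irreducible, and Lemma \ref{lem:eigen}(1) applies.
\end{proof}

\begin{proposition}\label{prop:clifford}
Let $X\leq Sp(W)$ be an $\omega$-group, let $N\lhd X$, and let $U$ be a homogeneous component of $W_N$. Then one of the following holds.
\begin{enumerate}
\item The group $N$ acts on $U$ by the scalars $\pm1$, and $N$ is an elementary abelian $2$-group.
\item The $\F_pN$-module $U$ is irreducible, its constituents are symplectic, and the centralizer in $Sp(U)$ of the image of $N$ is $\{\pm1\}$.
\end{enumerate}
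In particular, (1) holds if $N$ is abelian, or if $W_N$ has an orthogonal constituent.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:count}, $U$ is nondegenerate and has the $\omega$-eigenvector property for its stabilizer $S$. Let $\E$ be the center of the image of $\F_pN$ in $\End(U)$. This is a field, preserved by the adjoint map $*$, and each $x\in S$ induces an automorphism $\tau_x$ of $\E$ by conjugation. Define $\langle u,w\rangle\in\E$ by
\[\tr_{\E/\F_p}(z\langle u,w\rangle)=(zu,w)\qquad\text{for all } z\in\E.\]
This form is nondegenerate and $\E$-linear in $u$. It satisfies $\langle w,u\rangle=-\langle u,w\rangle^*$ and $\langle xu,xw\rangle=\tau_x\langle u,w\rangle$. By comparing orders, we see that
\begin{equation}\label{eq:twopower}
\tau_x(z)\notin\{\omega^2z,\ \omega^4z\}\quad\text{whenever $z\in\E^\times$ has $2$-power order.}
\end{equation}

Suppose that $*$ is nontrivial on $\E$. Then the form is skew-Hermitian, and $\langle u,u\rangle$ takes every value $z$ with $z^*=-z$. The $2$-part of a nonzero such element is another, so we may choose $u$ with $z=\langle u,u\rangle$ of $2$-power order. If $xu=\omega u$, then $\tau_x(z)=\omega^2z$, contrary to \eqref{eq:twopower}.

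So the form is $\E$-bilinear and alternating. Write $U=U_0\otimes_\E M$, where $U_0$ is an absolutely irreducible $\E N$-module and $N$ is trivial on $M$. Then $U_0$ is self-dual, and our form is the product of forms on the two factors, one alternating and the other symmetric. If $\dim_\E U_0=1$, then $N$ acts on $U$ by $\pm1$. The homogeneous components are conjugate under $X$, so (1) holds. If $\dim_\E M=1$, then (2) holds.

Suppose that both dimensions are at least $2$, and rename the factors so that $U=P\otimes_\E P'$ with $P$ symplectic and $P'$ orthogonal. Each $x\in S$ normalizes both $\End_\E(P)$ and $\End_\E(P')$. So it acts as $x_1\otimes x_2$, where $x_1$ and $x_2$ are $\tau_x$-semilinear similitudes with inverse multipliers. For $u=\sum_i a_i\otimes b_i$, define $\pi_u\in\End_\E(P)$ by
\[\pi_u(a)=\sum_{i,j}\langle b_i,b_j\rangle\langle a_j,a\rangle a_i.\]
Then $\pi_{xu}=x_1\pi_ux_1^{-1}$ and $\pi_{\omega u}=\omega^2\pi_u$. Thus $xu=\omega u$ implies that $\tau_x(\tr\,\pi_u^2)=\omega^4\,\tr\,\pi_u^2$. Choose $u=a_1\otimes b_1+a_2\otimes b_2$ with $\langle a_1,a_2\rangle=1$, $\langle b_1,b_2\rangle=0$ and $\beta_i=\langle b_i,b_i\rangle\neq0$. After scaling $b_i$, we may assume that $\beta_i$ has $2$-power order. Now $\tr\,\pi_u^2=-2\beta_1\beta_2$, which again contradicts \eqref{eq:twopower}.
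\end{proof}

\begin{lemma}\label{lem:tensor}
In Proposition \ref{prop:clifford}, suppose that $N\neq1$ is a product of components of $X$. Then exactly one of them acts nontrivially on $U$.
\end{lemma}

\begin{proof}
Case (2) holds. With the notation of the last proof, $U=U_1\otimes_\E\cdots\otimes_\E U_t$, with one factor for each component acting nontrivially. Each $U_i$ is self-dual of dimension at least $2$, and $\langle\ ,\ \rangle$ is the product of forms on the $U_i$. The group $S$ acts semilinearly and permutes the algebras $\End_\E(U_i)$, so it preserves the set of pure tensors.

If $t=2$, the subgroup of $S$ which normalizes both components contains $N$ and all $\ell$-elements of $S$, so it induces an $\omega$-group on $U$. But $U$ is homogeneous and reducible for the first component, contrary to Proposition \ref{prop:clifford}.

If $t\geq3$, choose independent $a_i,b_i\in U_i$ with $\langle a_i,b_i\rangle\neq0$, and put $a=a_1\otimes\cdots\otimes a_t$ and $b=b_1\otimes\cdots\otimes b_t$. After scaling, $(a,b)\neq0$. The only pure tensors in the span of $a_2\otimes\cdots\otimes a_t$ and $b_2\otimes\cdots\otimes b_t$ are the multiples of these two. Hence $a+b$ has just one expression as a sum of two pure tensors. An $\ell$-element $x$ with $x(a+b)=\omega(a+b)$ cannot interchange $\E a$ and $\E b$, so $xa=\omega a$ and $xb=\omega b$. This contradicts $(a,b)\neq0$.
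\end{proof}

\section{Normal Subgroups}\label{sec:Normal}

We keep the notation of Section \ref{sec:Initial}.

\subsection{Normal $2$-Subgroups}

Let $R\leq Sp(W)$ be an irreducible extraspecial group of order $2^{1+2a}$. Then $\dim W=2^a$, and $R$ is absolutely irreducible and of minus type. If $Y$ is its normalizer in $Sp(W)$, then $Y/R$ embeds in $O_{2a}^-(2)$ through its action on $\bar R=R/\{\pm1\}$.

For $a\leq3$, the order of $Y$ is prime to $p$, so the Brauer character $\varphi$ of $W$ is a real-valued ordinary character. Coset representatives for $\bar R$ give a basis of the matrix algebra of the corresponding complex representation. Computing the trace of conjugation by $x\in Y$ in this basis, we get the familiar formula
\begin{equation}\label{eq:trace}
\varphi(x)^2\in\{0,\ |C_{\bar R}(x)|\},\quad\text{with $\varphi(x)\neq0$ if $x$ has odd order.}
\end{equation}
Since $R$ spans the matrix algebra, $\varphi$ does not vanish on the whole of any coset of $R$.

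\begin{lemma}\label{lem:extraspecial}
If an $\omega$-group has an irreducible extraspecial normal subgroup $R$ of order $2^{1+2a}$, then $a\leq2$.
\end{lemma}

\begin{proof}
First let $a=3$. We claim that some $w\in W$ has trivial stabilizer in $R$ and is not an $\omega$-eigenvector of any $\ell$-element of $Y$. A nonzero vector with nontrivial stabilizer is fixed by one of the $54$ noncentral involutions of $R$, and each of these has a fixed space of dimension $4$.

The group $O_6^-(2)$ is the Weyl group of type $E_6$, acting on the root lattice modulo $2$. If an $\ell$-element of $Y/R$ has a fixed space of dimension $f$ on $\bar R$, it lifts to $2^{6-f}$ $\ell$-elements of $Y$. For $x\in Y$ of order $3$ and $p=7$, we have $\varphi(x)=8-3e$, where $e$ is the dimension of the $\omega$-eigenspace. Using \eqref{eq:trace}, the three classes of elements of order $3$ in $O_6^-(2)$ give the following.
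\[\begin{array}{c|c|c|c|c}
\text{class size}&f&\text{lifts, at most}&\varphi(x)&e\\ \hline
240&4&960&-4&4\\
480&2&7680&2&2\\
80&0&5120&-1&3
\end{array}\]
The other nontrivial $3$-elements have order $9$, and their cubes belong to the last row. An $\omega$-eigenvector of such an element lies in the $2$-dimensional fixed space of its cube. So for $p=7$, the number of nonzero vectors to be avoided is at most
\[(960+54)(7^4-1)+(7680+5120)(7^2-1)+5120(7^3-1)=4799040<7^8-1.\]
For $p=11$, there are $5184$ nontrivial $5$-elements in $O_6^-(2)$, all of order $5$ and with $f=2$. Their lifts have rational trace by \eqref{eq:trace}, so their $\omega$-eigenspaces have dimension at most $2$. As $5184\cdot16(11^2-1)+54(11^4-1)<11^8-1$, the claim follows.

Now let $a\geq3$ be arbitrary, and write $R$ as a central product $R_0R_1$, with $R_0$ of minus type and order $2^7$. Choose an elementary abelian subgroup $A\leq R_1$ of order $2^{a-3}$ with $-1\notin A$. Then $C_R(A)=R_0\times A$, and the fixed space $W_0$ of $A$ is a nondegenerate irreducible $R_0$-module. Choose $w\in W_0$ as in the claim. Its stabilizer in $R$ contains $A$ but not $-1$. So this stabilizer is abelian, lies in $R_0\times A$, and equals $A$. An $\ell$-element $x$ which normalizes $R$ and has $xw=\omega w$ must then normalize $A$. It therefore acts on $W_0$ and normalizes the image of $R_0$ there, contrary to the choice of $w$.
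\end{proof}

The hypothesis of the next result is weaker than rationality, so that it can be used inductively.

\begin{proposition}\label{prop:O2}
Let $X\leq Sp(W)$ be an $\omega$-group containing $-1$. Suppose that every $\chi\in\irr(X)$ with $-1\notin\ker\chi$ is rational-valued. Then $O_2(X)$ is abelian.
\end{proposition}

\begin{proof}
Take a counterexample with $\dim W$ minimal, and put $R=O_2(X)$. Suppose that $X$ has an abelian normal subgroup $A$ properly containing $\{\pm1\}$. By Proposition \ref{prop:clifford}, $A$ is an elementary abelian $2$-group. Let $\lambda\colon A\to\{\pm1\}$ be a weight of $W$, with weight space $W_\lambda\neq W$ and stabilizer $X_\lambda$. The image $X_1$ of $X_\lambda$ in $Sp(W_\lambda)$ is an $\omega$-group containing $-1$.

Let $\psi\in\irr(X_1)$ with $-1\notin\ker\psi$. As a character of $X_\lambda$, it lies over $\lambda$, so $\ind_{X_\lambda}^X(\psi)$ is irreducible, and it is rational-valued by hypothesis. Since $\lambda$ is also rational-valued, the uniqueness in the Clifford correspondence shows that $\psi$ is rational-valued. By minimality, $O_2(X_1)$ is abelian, and hence elementary abelian. Thus $R_\lambda=R\cap X_\lambda$ acts by signs on some line in $W_\lambda$. Inducing this line to $R$ gives an orthogonal constituent of $W_R$. Proposition \ref{prop:clifford} now makes $R$ abelian, a contradiction.

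So there is no such $A$, and $R$ is extraspecial by Hall's theorem. Then $W_R$ is homogeneous, and it is irreducible by Proposition \ref{prop:clifford}. Lemma \ref{lem:extraspecial} gives $|R|=2^{1+2a}$ with $a\leq2$. By Gallagher's theorem, the characters $\varphi\xi$ with $\xi\in\irr(X/R)$ are irreducible and distinct. They are all rational-valued, so $\varphi$ is rational-valued and $X/R$ is a rational group. By \eqref{eq:trace} and the remark after it, each element of $X/R$ has a fixed space of even dimension on $\bar R$. This says that $X/R$ lies in $\Omega_2^-(2)\cong C_3$ or in $\Omega_4^-(2)\cong A_5$.

The only rational subgroups of these with order divisible by $\ell$ are the subgroups $S_3<A_5$, with $\ell=3$. Then $\dim W=4$ and $X$ has at most $2\cdot16<7^2$ nontrivial $3$-elements, contrary to Lemma \ref{lem:count}.
\end{proof}

\subsection{Nonsolvable Normal Subgroups}

\begin{lemma}\label{lem:quasisimple}
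Let $X\leq Sp(W)$ be an $\omega$-group with an irreducible quasisimple normal subgroup $K$ such that $T=K/Z(K)\in\cL$. Then $(K,p,\dim W)$ is $(2.A_5,11,2)$ or $(2.A_7,7,4)$.
\end{lemma}

\begin{proof}
Let $n=\dim W$, which is even. By Proposition \ref{prop:clifford}, the constituents of $W_K$ are symplectic and $C_X(K)\leq\{\pm1\}$. So $|Z(K)|\leq2$, and by Lemma \ref{lem:count}, $\aut(T)$ has more than $p^{n/2}\geq7^{n/2}$ nontrivial $\ell$-elements.

The $\ell$-elements of $\aut(T)$ lie in $T$, except that for $PSL_3(4)$ and $\Omega_8^+(2)$ they lie in $T.3$. The group $PGL_3(4)$ has $4832$ nontrivial $3$-elements and $8064$ nontrivial $5$-elements, both fewer than $7^5$. Also
\[|PSp_4(3)|<7^6,\quad |A_9|<7^7,\quad |Sp_6(2)|<|PSU_4(3)|<7^8,\quad 3|\Omega_8^+(2)|<7^{11}.\]
Proposition \ref{prop:degrees}(3) thus excludes the five groups of Lie type, as well as $A_8$ and $A_9$.

So $T=A_s$. A self-dual irreducible $\bar\F_pA_s$-module occurs with multiplicity one in an irreducible module for $S_s$. The latter is orthogonal, and hence so is the former. Therefore $K=2.A_s$. For $s\geq12$, Proposition \ref{prop:degrees}(1) gives $n\geq32$ and $n\geq 2^{(s-4)/2}$, so that $7^{n/2}>s!$. For $s=10$ or $11$, it gives $n\geq16$. But $A_{11}$ has only $2359610<7^8$ nontrivial $3$-elements, and $|A_{11}|<11^8$. So $s\leq7$.

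The groups $A_5$, $A_6$ and $A_7$ have at most $24$, $144$ and $504$ nontrivial $\ell$-elements, so $n$ is at most $2$, $4$ and $6$, respectively. For $s=5$, we must have $p=11$, since $5$ does not divide $|Sp_2(7)|$. For $s=7$, Proposition \ref{prop:degrees}(3) gives $n=4$ and $p=7$.

Finally, let $s=6$, so that $n=4$. The two classes of $40$ elements of order $3$ in $K$ have character values $-2$ and $1$, and the $144$ elements of order $5$ have value $-1$. So the number of nonzero $\omega$-eigenvectors of $\ell$-elements is at most $40\cdot48+40\cdot6<7^4-1$ if $p=7$, and at most $144\cdot10<11^4-1$ if $p=11$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:monomial}
Let $X\leq S p(W)$ be an $\omega$-group. Let $Q\leq N$ be normal subgroups of $X$ such that $Q$ is abelian, $-1\in Q$, $N$ is irreducible, and $N/Q\cong T^t$ with $T\in\cL$ and $t\geq1$. Then $Q=\{\pm1\}$.
\end{lemma}

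\begin{proof}
Suppose not, and let $E$ be the product of the components of $N$. The three subgroups lemma gives $N=EC_N(E)$, so $W_E$ is homogeneous. If $E\neq1$, Proposition \ref{prop:clifford} gives $Q\leq C_X(E)=\{\pm1\}$. Hence $E=1$, which means that $N/Q$ acts faithfully on $Q$.

Let $A\geq Q$ be a maximal abelian normal subgroup of $X$. Then $A$ is an elementary abelian $2$-group and $NA/A\cong T^t$. Suppose that $A$ has $k$ weight spaces on $W$, each of dimension $d$. By Lemma \ref{lem:count}, $d$ is even. Put $C=C_X(A)$. Then $P=X/C$ is a permutation group of degree $k$ with a transitive normal subgroup $T^t$. The centralizer of a transitive group is semiregular, so
\begin{equation}\label{eq:P}
|P|\leq k\cdot t!\cdot|\aut(T)|^t.
\end{equation}

Since $C\cap NA=A$, the group $C$ acts trivially on both $A$ and $NA/A$. Also $C_X(NA)=\{\pm1\}$. So $C/\{\pm1\}$ embeds in the cocycle group $Z^1(T^t,A)$, and is an elementary abelian $2$-group. By maximality, $Z(C)=A$. It follows that the constituents of $W_C$ have degree $[C:A]^{1/2}$, and so $[C:A]\leq d^2$. Thus $|C/\{\pm1\}|\leq2^{k-1}d^2$. If $e$ is the number of $\ell$-elements of $P$, Lemma \ref{lem:count} now gives
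\begin{equation}\label{eq:monomial}
2^{k-1}d^2e>7^{kd/2},\qquad\text{and hence}\qquad 2e>(7/2)^k,
\end{equation}
because $7^{kd/2}/d^2$ increases with $d\geq2$. We show that this is impossible.

Suppose that $t\geq2$, and let $\mu$ be the minimal permutation degree of $T$. For each $T\in\cL$, we have $|T|\geq\mu^2$ and $|\aut(T)|\leq\mu^{\mu-1}$. Choose a minimal set of factors of $T^t$ whose product is transitive, say $j$ of them. Adjoining these one at a time multiplies the orbit length by at least $\mu$ at each step, so $k\geq\mu^j$. The product of the other factors is semiregular, so $k\geq\mu^{2(t-j)}$. Thus $k\geq\mu^2\geq25$ and $t\leq\frac32\log_\mu k\leq\ln k$. By \eqref{eq:P},
\[2|P|\leq 2k\,(\ln k)^{\ln k}\,k^{3(\sqrt k-1)/2}.\]
This is less than $(7/2)^k$ for $k\geq25$, contrary to \eqref{eq:monomial}.

So $t=1$. If $T$ is not alternating, then $k\geq21$ and $|\aut(T)|<1.1\cdot10^9$, and \eqref{eq:P} again contradicts \eqref{eq:monomial}. Let $T=A_s$. The $\ell$-elements of $P$ lie in $T\times C_P(T)$, so $2e\leq k\cdot s!$. If $k>s$, then $k$ is at least $6,10,15,15$ for $s=5,6,7,8$, respectively, and at least $s(s-1)/2$ for $s\geq9$. In each case $k\cdot s!<(7/2)^k$.

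Thus $k=s$ and $2e\leq s!$, and \eqref{eq:monomial} forces $s\geq8$. The stabilizer in $NA$ of a weight space acts irreducibly on it. As $d\geq2$, its image in $Sp_d(p)$ is an extension of $\{\pm1\}$ with quotient $A_{s-1}$. This image contains an elementary abelian $3$-group of rank $i=\lfloor(s-1)/3\rfloor\geq2$, whose nontrivial weights occur in inverse pairs. Hence $d\geq2i$. Since $7^i\geq4s$, we get
\[7^{sd/2}/d^2\geq 7^{si}/(2i)^2\geq(4s)^s/s^2\geq2^ss!,\]
contrary to the first inequality in \eqref{eq:monomial}.
\end{proof}

\section{Semisimple Elements}\label{sec:Semisimple}

The method of the next lemma is similar to that of \cite{FS, Tre}. We need in addition to avoid a given prime and to allow for a center.

\begin{lemma}\label{lem:semisimple}
For each $m$, there is a constant $B=B(m)$ with the following property. Let $p$ be any odd prime, and let $K$ be a quasisimple group with $|K|>B$ and $K/Z(K)$ not alternating. Then there is a $p$-regular element $y\in K$ such that:
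\begin{enumerate}
\item no automorphism of $K$ maps $y$ to $yz$ with $1\neq z\in Z(K)$;
\item for some $\sigma\in\Delta_m$, no automorphism of $K$ maps $y^\sigma$ into $yZ(K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $C$ for various constants depending only on $m$. We may assume that $T=K/Z(K)$ is of Lie type and has no exceptional multiplier. Let $\mathbf G$ be the corresponding adjoint algebraic group, of rank $r$, and let the field of definition have order $q=p_0^f$ with $p_0$ prime. Then $|\out(T)|\leq Crf$ and $\dim\mathbf G\leq Cr^2$.

Suppose that $y$ is semisimple and fails (2). The images in $T$ of the elements $y^\sigma$ lie in at most $|\out(T)|$ classes, so together they have at most $Cr^3f$ eigenvalues on $\mathrm{Lie}(\mathbf G)$. By \eqref{eq:delta},
\begin{equation}\label{eq:eigenorder}
\text{every eigenvalue of $y$ on $\mathrm{Lie}(\mathbf G)$ has order at most } C(r^3f)^2.
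\end{equation}
It is therefore enough to find a $p$-regular semisimple $y$ satisfying (1) for which \eqref{eq:eigenorder} bounds $r$ and $q$.

Let $r\geq10$. Then $K$ is classical and contains a central quotient of a naturally embedded $SL_s(q)$, where $s=\lfloor r/2\rfloor$. Consider the two largest odd integers $j\leq s$. The two numbers $(q^j-1)/(q-1)$ are coprime, so we may choose $j$ to make this number prime to $p$. It is odd and prime to $q+1$, and its part at the primes dividing $q-1$ is a divisor of $j$. So its largest divisor $e$ prime to $q^2-1$ satisfies $e\geq q^{s-4}/s$. Take $y$ of order $e$ in a Singer subgroup of $SL_j(q)$. Then (1) holds, because $e$ is prime to $|Z(K)|$. If $\zeta$ is an eigenvalue of $y$ in $SL_j(q)$, then $\zeta^{q-1}$ is an eigenvalue on $\mathrm{Lie}(\mathbf G)$, and it has order $e$. So \eqref{eq:eigenorder} bounds $r$ and $q$.

Let $r<10$, so that $e=|Z(K)|$ is bounded. There is a $p$-regular semisimple element $y_0\in K$ of order at least $(q-1)/2$. Indeed, in a Suzuki group we may use one of the tori of orders $q-1$ and $q+\sqrt{2q}+1$, and otherwise one of the two tori in a subgroup $SL_2(q)$ or $PSL_2(q)$. Put $y_i=y_0^{e^i}$, and let $A_i$ be the stabilizer of $y_iZ(K)$ in $\aut(K)$. Then $A_i\leq A_{i+1}$.

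The centralizer of $y_i$ in $\mathbf G$ is generated by a fixed maximal torus, some root subgroups, and some Weyl group elements. So there are at most $C$ possibilities for $A_i\cap\mathrm{Inn}(K)$. Hence $A_i=A_{i+1}$ for some $i\leq C+\log_2|\out(T)|$. Every element of $A_i$ fixes $y=y_i^e=y_{i+1}$, so $y$ satisfies (1). The image of $y$ in $T$ has order at least $(q-1)/(2e^{i+2})\geq q/(Cf^C)$. Thus \eqref{eq:eigenorder} gives $q\leq Cf^C$, which bounds $q$ because $q\geq2^f$.
\end{proof}

\section{Main Results}\label{sec:Main}

We can now state our two theorems. The first is Thompson's conjecture.

\begin{theorem}\label{thm:rational}
Let $G$ be a finite group whose characters are all rational-valued. Then every cyclic composition factor of $G$ has order $2$, $3$ or $5$.
\end{theorem}

The group $S_3$ and the Frobenius group $C_5^2\rtimes Q_8$ are rational, so with Theorem \ref{thm:known}(1) we obtain the complete list.

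\begin{corollary}
A finite simple group is a composition factor of some rational group if and only if it is one of
\[C_2,\quad C_3,\quad C_5,\quad A_s\ (s\geq5),\quad PSp_4(3),\quad Sp_6(2),\quad \Omega_8^+(2),\quad PSL_3(4),\quad PSU_4(3).\]
\end{corollary}

The second theorem applies to every finite group.

\begin{theorem}\label{thm:exponent}
For each positive integer $m$, there is a constant $b(m)$ with the following property. If $G$ is a finite group and the exponent of $\gal(\Q(G)/\Q)$ divides $m$, then every composition factor of $G$ is alternating or has order at most $b(m)$.
\end{theorem}

\begin{corollary}
Fix $k$. Only finitely many non-alternating simple groups, cyclic or not, are composition factors of finite groups $G$ satisfying one of the following.
\begin{enumerate}
\item $[\Q(\chi):\Q]\leq k$ for all $\chi\in\irr(G)$.
\item The generators of each cyclic subgroup of $G$ lie in at most $k$ conjugacy classes.
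\item The group of central units of $\Z G$ has rank at most $k$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Dirichlet's unit theorem, (3) implies that $[\Q(\chi):\Q]\leq2k+2$ for all $\chi\in\irr(G)$. So in each case Theorem \ref{thm:exponent} applies with $m=(2k+2)!$.
\end{proof}

Each of the two theorems will follow from a proposition on modules.

\begin{proposition}\label{prop:norational}
Let $p\in\{7,11\}$ and let $\omega\in\F_p^\times$ have order $(p-1)/2$. Then no $\omega$-group is rational.
\end{proposition}

\begin{proof}
Suppose that $H\leq Sp(V)$ is a rational $\omega$-group. Replacing $H$ by $H\times\{\pm1\}$ if necessary, we may assume that $-1\in H$. Its nonabelian composition factors lie in $\cL$ by Theorem \ref{thm:known}.

We first show that $H$ has no component. Suppose that $K$ is one, let $N$ be the product of its conjugates, and put $W=[V,K]$. By Lemma \ref{lem:tensor}, $V$ is the direct sum of the distinct $H$-conjugates of $W$. The stabilizer of $W$ is $N_H(K)$, and $K$ is trivial on the other summands. So $K$ is faithful on $W$, and $N_H(K)$ induces an $\omega$-group $X\leq Sp(W)$.

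By Proposition \ref{prop:clifford}, $W$ is an orthogonal sum of pairwise nonisomorphic irreducible $\F_pK$-modules. These are permuted transitively by $X$, and $C_X(K)$ acts on each of them by $\pm1$. Applying Lemma \ref{lem:quasisimple} to one of them leaves two cases.

In the first, $p=11$, $K=2.A_5$, and the summands have dimension $2$. The Brauer character of $V_K$ is rational-valued, and hence so is that of $W_K$. Therefore $W=U\oplus U'$, where $U$ and $U'$ are the two modules of dimension $2$. Since $X/K$ is a $2$-group, the $5$-elements of $X$ lie in $K$. But an element of $K$ with eigenvalues $\omega^{\pm1}$ on $U$ has eigenvalues $\omega^{\pm2}$ on $U'$. So the $\omega$-eigenvector property fails for the vectors outside $U\cup U'$.

In the second, $p=7$, $K=2.A_7$, and the summands have dimension $4$. There is only one such module, so $\dim W=4$. Now $K$ is a maximal subgroup of $Sp_4(7)$ by \cite[Table 8.13]{BHR}, and so $X=K$. An element of order $7$ in $K$ is inverted by an element of $H$, which must normalize $K$. It is then inverted in $X=K$, which is false.

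So $H$ has no component. Proposition \ref{prop:clifford} shows that $H$ has no nontrivial abelian normal subgroup of odd order. Hence $F^*(H)=Q$, where $Q=O_2(H)$. By Proposition \ref{prop:O2}, $Q$ is abelian. Thus it is elementary abelian, and $C_H(Q)=Q$. As $H$ is not a $2$-group, we may choose a minimal normal subgroup $N/Q$ of $H/Q$. Then $N$ is nonabelian, so case (2) of Proposition \ref{prop:clifford} holds for $N$.

If $N/Q$ is abelian, then $N=Q\rtimes R$ with $R$ abelian of odd order. Each irreducible $\bar\F_pN$-module is induced from a linear character $\lambda\xi$ of $QR_\lambda$, where $\lambda$ is a character of $Q$ and $\xi$ is a character of its stabilizer $R_\lambda$. It is self-dual only if $\xi=\xi^{-1}$. In that case $\xi=1$ and the module is orthogonal, a contradiction.

Thus $N/Q\cong T^t$ with $T\in\cL$. Let $U$ be any homogeneous component of $V_N$. The image of $N$ in $Sp(U)$ is irreducible and nonabelian. By Lemma \ref{lem:monomial}, applied to the $\omega$-group induced on $U$, the group $Q$ acts on $U$ by scalars. Hence $N$ centralizes $Q$, contrary to $C_H(Q)=Q$.
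\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Suppose that the statement fails. By Theorem \ref{thm:known}(2), $G$ has a chief factor $V$ of $p$-power order with $p\in\{7,11\}$. Let $H=G/C_G(V)$ and let $\omega$ have order $(p-1)/2$. By Lemma \ref{lem:chief} with $m=1$, the module $V$ has the $\omega$-eigenvector property, and all Brauer characters of $H$ are rational-valued. So $V$ is absolutely irreducible and self-dual, and it carries a nondegenerate $H$-invariant bilinear form. For each $v\in V$ we have $(v,v)=\omega^2(v,v)$, so this form is alternating. Thus $H$ is a rational $\omega$-group, contrary to Proposition \ref{prop:norational}.
\end{proof}

We turn to Theorem \ref{thm:exponent}. Fix $m$ with $12\mid m$, and fix $B\geq7$ as in Lemma \ref{lem:semisimple}. Let $p>B$ be a prime, and let $\omega$ now be a generator of the group of $m$th powers in $\F_p^\times$.

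Call a group \emph{tame} if it is a central product of a nilpotent group and quasisimple groups, each of which has order at most $B$ or has an alternating simple quotient. Quotients of tame groups are tame. Call a triple $(H,V,L)$ \emph{admissible} if the following hold:
\begin{itemize}
\item $V$ is an irreducible $\F_pH$-module with the $\omega$-eigenvector property;
\item $L$ is a tame normal subgroup of $H$;
\item $\Delta$ fixes every member of $\ibr(H)$ which lies over a constituent of $V_L$.
\end{itemize}

\begin{proposition}\label{prop:admissible}
If an admissible triple exists, then $p$ is bounded in terms of $m$.
\end{proposition}

\begin{proof}
Choose an admissible triple with $n=\dim V$ minimal. Passing to $H/C_H(V)$, we may assume that $V$ is faithful, so that $O_p(H)=1$. As before, $C$ denotes various constants depending only on $m$.

\medskip
\emph{Step 1. We may take $L=F^*(H)$.}

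Since $L\leq F^*(H)$, it is enough to show that $F^*(H)$ is tame. If it is not, then Lemma \ref{lem:semisimple} applies to some component $K$ of $H$. This component does not lie in $L$, so it centralizes $L$. Take $y$ and $\sigma$ as in that lemma. By (2) there, $y\notin Z(K)$.

Suppose that $h\in H$ conjugates $y$ or $y^\sigma$ into $Ly$. Every component other than $K$ which is conjugate to $K$ centralizes $LK$, so $h$ must normalize $K$. The conjugate then lies in $(L\cap K)y\subseteq Z(K)y$. By the choice of $y$, it follows that $Ly$ contains no $H$-conjugate of $y^\sigma$, and no $H$-conjugate of $y$ other than $y$.

Let $\theta$ be a constituent of $V_L$. Define a function $\beta$ on the $p$-regular elements of $L\langle y\rangle$ by $\beta(xy)=\theta(x)$ for $x\in L$, and $\beta=0$ outside $Ly$. This is a linear combination of extensions of $\theta$. So $\gamma=\ind_{L\langle y\rangle}^H(\beta)$ is a linear combination of members of $\ibr(H)$ lying over $\theta$, and admissibility gives $\gamma(y)=\gamma(y^\sigma)$. But the previous paragraph shows that $\gamma(y)>0$ and $\gamma(y^\sigma)=0$, a contradiction.

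\medskip
\emph{Step 2. If $N\lhd H$ is abelian, or is the product of the conjugates of a component, then all constituents of $V_N$ are faithful.}

Since $p>B$ and $L=F^*(H)$ is tame, Lemma \ref{lem:descent} applies to $N$. For $M\lhd N$, let $V(M)$ be the sum of the irreducible $\F_pN$-submodules of $V$ with kernel $M$. Choose $M$ with $V(M)\neq0$, and put $S=N_H(M)$. Then $V$ is induced from the $\F_pS$-module $V(M)$, which is therefore irreducible and has the $\omega$-eigenvector property. The group $S$ contains $N$ and all components of $H$, so $L\cap S$ is tame.

Let $\psi\in\ibr(S)$ lie over a constituent $\eta$ of $V(M)_{L\cap S}$. By Lemma \ref{lem:descent}, both $\ind_{L\cap S}^L(\eta)$ and $\ind_S^H(\psi)$ are irreducible. The first is a constituent of $V_L$, and the second lies over it. So $\Delta$ fixes $\ind_S^H(\psi)$, and by the same lemma it fixes $\psi$. Thus $(S,V(M),L\cap S)$ is admissible. By minimality $V(M)=V$, and so $M=1$.

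\medskip
\emph{Step 3. If a component $K$ has simple quotient $A_s$, then $s\leq\max(30,n^{2/3})$.}

Suppose not, so that $n<s^{3/2}<s(s-5)/4$. By Step 2, each constituent of $V_L$ is nontrivial on every component. If $K$ had another conjugate, we would have $n\geq(s-2)^2$ by Proposition \ref{prop:degrees}. So $K\lhd H$, and the same proposition shows that $K=A_s$ and that $V_K$ is a multiple of the deleted permutation module $D$.

Make $D$ an $H$-module through the map $H\to\aut(K)=S_s$. Then $V\cong D\otimes U$, where $U$ is an irreducible $\F_p[H/K]$-module. Let $a\in D$ be the image of $(2,-1,-1,0,\dots,0)$. Any element of $S_s$ which preserves the line through $a$ fixes $a$. Applying the $\omega$-eigenvector property to the vectors $a\otimes u$, we see that $U$ has this property too.

Let $\varphi$ be the Brauer character of $D$, which is rational-valued, and let $\xi\in\ibr(H/K)$ lie over a constituent of $U_{L/K}$. Then $\varphi\xi$ is irreducible and lies over a constituent of $V_L$, so it is fixed by $\Delta$. Each $p$-regular element of $H/K$ has a $p$-regular preimage which acts on $K$ as the identity or as a transposition, and $\varphi$ is nonzero on this preimage. Hence $\Delta$ fixes $\xi$. So $(H/K,U,L/K)$ is admissible, contrary to minimality.

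\medskip
\emph{Step 4. We have $|H|\leq C^n$.}

Put $F=F(H)$. By Step 2, every abelian normal subgroup of $H$ is cyclic, so Hall's theorem applies to each $O_r(H)$. Let the extraspecial factor have order $r^{1+2a_r}$, with $a_r=0$ if it is trivial. The constituents of $V_F$ are faithful on $Z(F)$, and hence on $F$, so $\prod_r r^{a_r}\leq n$. It follows that $F$ is generated by at most $2\log_2n+2$ elements, and that the cyclic normal subgroup $Z=Z(F)\Phi(O_2(H))$ has index at most $4n^2$ in $F$.

The Brauer character of $V$ is fixed by $\Delta$, so $V_Z$ contains a whole $\Delta$-orbit of faithful linear characters. By \eqref{eq:delta}, $|Z|\leq Cn^2$. Thus $|F|\leq Cn^4$ and
\[|F|\,|\aut(F)|\leq(Cn^4)^{2\log_2n+3}\leq C^n.\]

Let $K_1,\dots,K_t$ be the components of $H$, with product $E$. Step 2 gives $2^t\leq n$. Steps 1 and 3 give $|\aut(K_i)|\leq Cn^{n^{2/3}}$. Hence
\[|\aut(E)|\leq t!\prod_i|\aut(K_i)|\leq C^n.\]
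Since $H/Z(F)$ embeds in $\aut(F)\times\aut(E)$, the claim follows.

\medskip
To finish, note that $\omega$ has order at least $(p-1)/m$. By \eqref{eq:delta}, we may assume that $\omega^\sigma\neq\omega$ for some $\sigma\in\Delta$, since otherwise $p$ is bounded. The Brauer character of $V$ is fixed by $\Delta$, so $\omega$ and $\omega^\sigma$ have the same multiplicity as eigenvalues of any element of $H$. Every $\omega$-eigenspace therefore has dimension at most $n/2$. By Lemma \ref{lem:eigen}(3), $p^{n/2}<|H|\leq C^n$, and so $p<C^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exponent}]
We may replace $m$ by $12m$. Let $T$ be a nonabelian composition factor of $G$ which is not alternating. Passing to a quotient, we may assume that $T$ is a factor of a minimal normal subgroup. An element of $G$ which conjugates $1\neq y\in T$ to $y^\sigma$ normalizes $T$. So no element of $T$ satisfies Lemma \ref{lem:semisimple}(2), and $|T|\leq B$.

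Now suppose that $G$ has a composition factor of prime order $p>B$, and let $V$ be a chief factor of $p$-power order. By Lemma \ref{lem:chief}, the triple $(G/C_G(V),V,1)$ is admissible. Proposition \ref{prop:admissible} bounds $p$ in terms of $m$.
\end{proof}

\end{document}
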